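\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[all]{xy}

\newcommand{\IZ}{\mathbb{Z}}\newcommand{\IQ}{\mathbb{Q}}\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}\newcommand{\bfL}{\mathbf{L}}
\newcommand{\cala}{\mathcal{A}}\newcommand{\calc}{\mathcal{C}}
\newcommand{\calf}{\mathcal{F}}\newcommand{\calk}{\mathcal{K}}\newcommand{\call}{\mathcal{L}}
\newcommand{\wt}[1]{\widetilde{#1}}\newcommand{\lf}{\mathrm{lf}}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{WQ}{Wall's Question}
\newtheorem*{QIQ}{Quasi-Isometry Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
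\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title[Quasi-isometries and manifold models]{On quasi-isometries and manifold models for Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{aspherical manifolds, quasi-isometric rigidity, total surgery obstruction}

\begin{document}

\begin{abstract}
We ask whether being the fundamental group of a closed aspherical topological manifold is a quasi-isometry invariant. We show that it is, in all dimensions at least five, among groups of finite cohomological dimension which satisfy the Farrell-Jones Conjecture. This was known for hyperbolic groups in dimensions at least six. More generally, we prove that a finitely presented Farrell-Jones Poincar\'e duality group of dimension $n\ge 5$ has a closed manifold model if and only if it coarsely embeds into a uniformly contractible manifold of dimension $n+1$.
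\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed aspherical $n$-manifold $M$. Then $\Gamma$ is a finitely presented \emph{Poincar\'e duality group of dimension $n$}, or $PD_n$-group. This means that $\Gamma$ is of type FP and that $H^k(\Gamma;\IZ\Gamma)$ is infinite cyclic for $k=n$ and zero otherwise. Moreover, $\Gamma$ has the large scale geometry of the contractible manifold $\wt M$. One may ask for a converse to either statement.

\begin{WQ}
Is every finitely presented $PD_n$-group the fundamental group of a closed aspherical $n$-manifold?
\end{WQ}

\begin{QIQ}
Suppose that a finitely generated group $\Gamma$ of finite cohomological dimension is quasi-isometric to the fundamental group of a closed aspherical $n$-manifold. Is $\Gamma$ itself the fundamental group of such a manifold?
\end{QIQ}

The first question appears in~\cite{Wall}. A counterexample in dimension four has been given in~\cite{OpenAI}. The second question is the version for groups of finite cohomological dimension of the problem whether fundamental groups of closed aspherical orbifolds form a quasi-isometrically rigid class, compare~\cite[Chapter~25]{DK}. Its algebraic part is known: $\Gamma$ is a $PD_n$-group by Gersten~\cite{Gersten}, see also Li~\cite{Li}. Hence it is a special case of Wall's Question.

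For $n\ge5$ the Farrell-Jones Conjecture reduces Wall's Question to the vanishing of one integer, the total surgery obstruction of $B\Gamma$. For homology manifolds this integer is Quinn's resolution obstruction~\cite{Quinn}. The Farrell-Jones Conjecture does not by itself say what its value is.

Bartels, L\"uck and Weinberger~\cite[Theorem~B]{BLW} showed that for a torsionfree hyperbolic $PD_n$-group with $n\ge 6$ the obstruction depends only on the boundary. This answers the Quasi-Isometry Question for these groups. Their proof uses that the boundary is a quasi-isometry invariant. This already fails for CAT(0)-groups~\cite{CK}, and for a general group no boundary is available. The obstruction is also known to vanish for a torsionfree finite extension of a Farrell-Jones aspherical manifold group, see Davis and L\"uck~\cite{DL}.

We answer the Quasi-Isometry Question for all Farrell-Jones groups and all $n\ge5$, and we answer Wall's Question for those Farrell-Jones groups which coarsely embed in codimension one. Manifolds are topological and without boundary, unless we say otherwise.

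\subsection{A special case}

A torsionfree group acting properly, cocompactly and isometrically on a finite-dimensional proper CAT(0)-space is a Farrell-Jones group of finite cohomological dimension. So the following is contained in Theorem~\ref{the:QI}.

\begin{theorem}[CAT(0)-groups]
Let $\Gamma$ be a torsionfree group with such an action. If $\Gamma$ is quasi-isometric to the fundamental group of a closed aspherical manifold of dimension $n\ge5$, then $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold.
\end{theorem}

\subsection{Main theorems}

The notions of coarse geometry used below and the notion of a Farrell-Jones group are recalled in Section~\ref{sec:prelim}.

\begin{theorem}[Quasi-isometric rigidity]\label{the:QI}
Let $\Gamma$ be a finitely generated group. Assume:
\begin{itemize}
\item $\Gamma$ is a Farrell-Jones group of finite cohomological dimension;
\item $\Gamma$ is quasi-isometric to a group $\Lambda$ which acts properly and cocompactly on a contractible manifold of dimension $n\ge5$.
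\end{itemize}
Then $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold.
\end{theorem}

The group $\Lambda$ need not be virtually torsionfree, and it is not assumed to be a Farrell-Jones group. In fact no second group is needed.

\begin{theorem}[Existence of manifold models]\label{the:main}
Let $\Gamma$ be a finitely presented $PD_n$-group with $n\ge5$ which is a Farrell-Jones group. Then the following assertions are equivalent:
\begin{enumerate}
\item\label{main:mfd} $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold;
\item\label{main:equiv} $\Gamma$ is coarsely equivalent to a uniformly contractible $n$-manifold;
\item\label{main:emb} $\Gamma$ coarsely embeds into a uniformly contractible $(n+1)$-manifold;
\item\label{main:act} $\Gamma$ acts properly on a contractible $(n+1)$-manifold.
\end{enumerate}
\end{theorem}

In~\eqref{main:equiv} and~\eqref{main:emb} the manifold may carry any proper metric which induces its topology. We require neither a group action nor bounded geometry.

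\begin{corollary}[Subgroups of codimension one]\label{cor:codim}
Let $W$ be an aspherical manifold of dimension $n+1\ge6$, not necessarily compact, whose fundamental group is a Farrell-Jones group. Then every finitely presented $PD_n$-subgroup of $\pi_1(W)$ is the fundamental group of a closed aspherical $n$-manifold.
\end{corollary}

The obstruction itself is a coarse invariant, whether or not it vanishes. In Definition~\ref{def:index} we attach a rational number $\ind(\Gamma)$ to every finitely presented orientable Farrell-Jones $PD_n$-group.

\begin{theorem}[The index]\label{the:index}
Let $\Gamma$ and $\Gamma'$ be finitely presented orientable Farrell-Jones $PD_n$-groups with $n\ge5$. Then:
\begin{enumerate}
\item\label{index:one} $\Gamma$ is the fundamental group of a closed aspherical manifold if and only if $\ind(\Gamma)=1$;
\item\label{index:QI} If $\Gamma$ and $\Gamma'$ are quasi-isometric, then $\ind(\Gamma)=\ind(\Gamma')$.
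\end{enumerate}
\end{theorem}

\begin{remark}[Outline of the proof]
We forget the $\Gamma$-action on the universal covering of $X=B\Gamma$ and compare two elements in the bounded $L$-theory of $\wt X$. One is the signature $\sigma(\wt X)$ of $\wt X$. The other is the signature $\mu(\wt X)$ of a manifold with a proper map of degree one to $\wt X$. A coarse embedding of codimension one forces them to agree (Section~\ref{sec:hyper}). The Farrell-Jones Conjecture, applied to a product category as coefficients, shows $\mu(\wt X)\neq0$ (Section~\ref{sec:index}). Therefore the transfer to bounded $L$-theory still detects the total surgery obstruction, although $\wt X\to X$ is an infinite covering (Section~\ref{sec:existence}).
\end{remark}

Section~\ref{sec:comparisons} relates the methods to earlier work and discusses the hypotheses.

\section{Coarse embeddings and the Farrell-Jones Conjecture}\label{sec:prelim}

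\subsection{Coarse embeddings}

All metric spaces are proper, and finitely generated groups carry a left invariant word metric. A map $f$ of metric spaces is a \emph{coarse embedding} if
\[
\rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y))
\]
for non-decreasing functions $\rho_\pm$ tending to infinity. It is a \emph{coarse equivalence} if, in addition, its image is coarsely dense. A homotopy is \emph{bounded} if its tracks have uniformly bounded diameter.

A metric space $Y$ is \emph{uniformly contractible along} a subset $S$ if for every $r$ there is $s$ such that the inclusion of balls $B_r(y)\to B_s(y)$ is nullhomotopic for all $y\in S$. For $S=Y$ we call $Y$ \emph{uniformly contractible}.

\begin{definition}[Admissible embedding]
A coarse embedding $f\colon\Gamma\to Y$ is \emph{admissible} if $Y$ is contractible and is uniformly contractible along $f(\Gamma)$. We say that a subset of $Y$ is \emph{near $\Gamma$} if it lies in a bounded neighborhood of $f(\Gamma)$.
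\end{definition}

\begin{remark}[Proper actions]\label{rem:actions}
If $\Gamma$ acts properly on a contractible manifold $Y$, then $Y$ has an invariant proper metric~\cite{AMN}. Every orbit map is a coarse embedding. It is admissible, since a nullhomotopy of a ball has compact image and can be translated. If the action is cocompact, then $Y$ is uniformly contractible and the orbit map is a coarse equivalence.
\end{remark}

A contractible manifold of dimension at least five is smoothable~\cite{KS}. So it has a smooth triangulation, and after subdividing we may assume that all simplices have diameter at most $1$.

\begin{lemma}\label{lem:extension}
Let $X$ be a finite simplicial model for $B\Gamma$, and equip $\wt X$ with an invariant path metric and a base vertex $x_0$. Let $f\colon\Gamma\to Y$ be admissible, where $Y$ is a finite-dimensional locally finite simplicial complex with simplices of bounded diameter. Then:
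\begin{enumerate}
\item There is a continuous coarse embedding $\iota\colon\wt X\to Y$ with $\iota(\gamma x_0)=f(\gamma)$;
\item Let $U\subseteq Y$ be a subcomplex near $\Gamma$ which contains $\iota(\wt X)$. There is a continuous coarse equivalence $r_U\colon U\to\wt X$ such that $r_U\iota$ is boundedly homotopic to the identity, and $\iota r_U$ is boundedly homotopic to the inclusion $U\to Y$.
\end{enumerate}
In particular, if $f$ is a coarse equivalence, then $\iota$ is a bounded, and hence proper, homotopy equivalence.
\end{lemma}

\begin{proof}
Send a vertex of $\wt X$ to $f(\gamma)$, where $\gamma x_0$ is a closest point of the orbit. Send a vertex of $U$ to $\gamma x_0$, where $f(\gamma)$ is a closest point of $f(\Gamma)$. Now construct the two maps, and then the two homotopies, one skeleton at a time. At each of the finitely many stages, the boundary of a cell is mapped into a ball of uniformly bounded radius, either in $\wt X$ or in $Y$ with center in $f(\Gamma)$. So the map extends over the cell inside a larger ball of uniformly bounded radius.
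\end{proof}

\subsection{Farrell-Jones groups}

A \emph{Farrell-Jones group} is a group satisfying the Full Farrell-Jones Conjecture, see~\cite[Chapters~13 and~16]{Lueck}. Hyperbolic groups, CAT(0)-groups, solvable groups and lattices in almost connected Lie groups are examples. The class is closed under subgroups and finite direct products. We use the following consequences.

\begin{theorem}[see~\cite{BL,Lueck}]\label{the:FJ}
Let $\Gamma$ be a torsionfree Farrell-Jones group. Then:
\begin{enumerate}
\item $\Wh(\Gamma)$, $\wt K_0(\IZ\Gamma)$ and $K_j(\IZ\Gamma)$ for $j<0$ vanish;
\item For every additive $\Gamma$-category with involution $\cala$ and every $k\in\IZ$, the assembly map
\[
H_k^\Gamma\bigl(E\Gamma;\bfL_\cala^{\langle-\infty\rangle}\bigr)\to L_k^{\langle-\infty\rangle}(\cala[\Gamma])
\]
is bijective. It is natural in $\cala$.
\end{enumerate}
\end{theorem}

Here $\cala[\Gamma]$ is the twisted group category. By the first assertion we may ignore decorations for $\IZ\Gamma$. It also implies that a finitely presented Farrell-Jones group of type FP has a finite model for $B\Gamma$. For a $PD_n$-group this model is a finite Poincar\'e complex.

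\section{Bounded signatures}\label{sec:bounded}

\subsection{Bounded $L$-theory}

We recall what we need from~\cite{FP,PRW} and~\cite[Appendix~C]{Ranicki}, using real coefficients.

For a metric space $Z$, let $\calc(Z)$ be the following additive category. An object is a family $(V_z)_{z\in Z}$ of finite-dimensional real vector spaces, such that every bounded set contains only finitely many $z$ with $V_z\neq0$. A morphism is a matrix of linear maps $V_z\to W_{z'}$ which vanish whenever $d(z,z')$ exceeds some constant. Passing to dual spaces defines an involution. A coarse embedding induces a fully faithful functor, and a coarse equivalence induces an equivalence. Maps at bounded distance induce isomorphic functors. Put
\[
\call_n(Z):=L_n^{\langle-\infty\rangle}(\calc(Z))\otimes\IQ .
\]

Let $\calk(Z)$ be the homotopy category of finite chain complexes in $\calc(Z)$. It is triangulated and has the duality $C\mapsto C^{n-*}$, which we denote on morphisms by $\alpha\mapsto\alpha^*$. Since $2$ is invertible, symmetric and quadratic structures agree. An $n$-dimensional Poincar\'e structure on $C$ is then, up to equivalence, a symmetric isomorphism $\varphi\colon C^{n-*}\to C$ in $\calk(Z)$. Equivalently, it is the non-singular form $b=\varphi^{-1}$. Its class in $\call_n(Z)$ is invariant under isometries, is additive under orthogonal sums, and changes sign with $\varphi$. Multiplying $\varphi$ by a positive real number does not change the isometry type.

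A finite-dimensional simplicial complex with a map to $Z$ is \emph{controlled} if the images of its simplices have uniformly bounded diameter and each bounded set meets only finitely many of them. Its simplicial chain complex is then an object of $\calk(Z)$. A map which commutes with the control maps up to bounded distance induces a morphism in $\calk(Z)$, which depends only on its bounded homotopy class.

A smooth manifold with a proper map $g$ to $Z$ is controlled for any sufficiently fine triangulation. If it is oriented, the dual cell decomposition shows that Poincar\'e-Lefschetz duality holds in $\calk(Z)$. Thus an oriented $n$-manifold $N$ has a \emph{bounded signature} $\sigma(N,g)\in\call_n(Z)$. It depends only on the proper oriented bordism class of $(N,g)$.

\subsection{Two elements}

For the rest of this section and in Section~\ref{sec:hyper}, let $X$ be a finite simplicial model for $B\Gamma$ which is an oriented Poincar\'e complex of dimension $n\ge5$. We identify $\calc(\Gamma)$ with $\calc(\wt X)$ by an orbit map.

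Sending $(\IZ\Gamma)^k$ to the constant family $(\IR^k)_{\gamma\in\Gamma}$ defines a functor from based free $\IZ\Gamma$-modules to $\calc(\Gamma)$ which respects the involutions. It induces the \emph{transfer}
\[
\tr\colon L^n(\IZ\Gamma)\otimes\IQ\;\cong\; L_n(\IZ\Gamma)\otimes\IQ\;\to\;\call_n(\wt X).
\]
The isomorphism here is the inverse of symmetrization.

Let $\sigma^*(X)\in L^n(\IZ\Gamma)$ be the symmetric signature and put $\sigma(\wt X):=\tr\sigma^*(X)$. This element is represented by $C_*(\wt X)$ together with the cap product with the locally finite fundamental class $[\wt X]$.

For an abelian group $A$, Poincar\'e duality and Shapiro's Lemma give
\begin{equation}\label{eq:lf}
H_k^{\lf}(\wt X;A)\cong H_k(\Gamma;\map(\Gamma,A))\cong H^{n-k}(\Gamma;\map(\Gamma,A))\cong
\begin{cases}A&k=n;\\0&k\neq n.\end{cases}
\end{equation}
So a proper map $g\colon N\to\wt X$ from an oriented $n$-manifold has a \emph{degree}, defined by $g_*[N]=\deg(g)\cdot[\wt X]$.

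\begin{lemma}\label{lem:mu}
There is a unique element $\mu(\wt X)\in\call_n(\wt X)$ such that
\[
\sigma(N,g)=\deg(g)\cdot\mu(\wt X)
\]
for every oriented smooth $n$-manifold $N$ and every proper map $g\colon N\to\wt X$.
\end{lemma}

\begin{proof}
It suffices to show that the degree is an isomorphism from the group of proper oriented bordism classes of such maps to $\IZ$.

Choose a compact smooth codimension zero submanifold $P\subseteq\IR^q$ with boundary which is homotopy equivalent to $X$. Then $\wt P$ is properly homotopy equivalent to $\wt X$. The Pontryagin-Thom construction for proper maps, compare~\cite[Section~1]{Quillen}, identifies the bordism group with $MSO^{q-n}(\wt P,\partial\wt P)$. By Lefschetz duality,
\[
H^j(\wt P,\partial\wt P;A)\cong H^{\lf}_{q-j}(\wt X;A).
\]
So by~\eqref{eq:lf} the Atiyah-Hirzebruch spectral sequence of this finite-dimensional pair is concentrated in the column $j=q-n$. Hence the edge homomorphism to $H^{q-n}(\wt P,\partial\wt P;\IZ)\cong\IZ$ is bijective. This homomorphism is the degree.
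\end{proof}

Let $g\colon M\to X$ be a map from a closed oriented smooth $n$-manifold, with symmetric signature $\sigma^*(M,g)\in L^n(\IZ\Gamma)$. The transfer of $\sigma^*(M,g)$ is the bounded signature of the $\Gamma$-covering of $M$, whose map to $\wt X$ has the same degree as $g$. Therefore
\begin{equation}\label{eq:trM}
\tr\sigma^*(M,g)=\deg(g)\cdot\mu(\wt X).
\end{equation}

\section{Computing the bounded signature in codimension one}\label{sec:hyper}

This section does not use the Farrell-Jones Conjecture.

\begin{theorem}\label{the:hyper}
If there is an admissible embedding $f\colon\Gamma\to Y$ into a manifold of dimension $n+1$, then $\sigma(\wt X)=\mu(\wt X)$.
\end{theorem}

We first fix some notation. Choose a smooth structure and an orientation on $Y$, and a map $\iota\colon\wt X\to Y$ as in Lemma~\ref{lem:extension}.

Approximate the distance from $f(\Gamma)$ by a smooth function and take the sublevel set of a large regular value. This gives a closed subset $U\subseteq Y$ near $\Gamma$ which contains $\iota(\wt X)$ and is a smooth codimension zero submanifold with boundary. Triangulate $Y$ with simplices of diameter at most $1$ such that $U$ is a subcomplex, and put $r:=r_U\colon U\to\wt X$.

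Let $A_j$ for $j\in J$ be the components of $Y\setminus\operatorname{int}U$. The boundary $N_j$ of $A_j$ is an oriented $n$-manifold and a closed subset of $U$. Let $m_j$ be the degree of the proper map $r|_{N_j}$.

\begin{lemma}\label{lem:gcd}
The greatest common divisor of the integers $m_j$ is $1$.
\end{lemma}

\begin{proof}
Lefschetz duality and excision give
\[
H_n^{\lf}(U)\cong H^1(U,\partial U)\cong H^1\bigl(Y,\textstyle\coprod_j A_j\bigr).
\]
As $H^1(Y)=0$, the coboundary map from $H^0(\coprod_j A_j)=\prod_J\IZ$ to this group is surjective. It sends $(c_j)$, up to sign, to the locally finite sum $\sum_j c_j[N_j]$. So we can write $\iota_*[\wt X]=\sum_jc_j[N_j]$.

Let $\omega\in H^n_c(\wt X)$ be the generator dual to $[\wt X]$, and evaluate $r^*\omega$ on both sides. The left side gives $1$, because $r\iota$ is properly homotopic to the identity. Only finitely many $N_j$ meet the compact support of a cocycle representing $r^*\omega$. Thus we obtain a finite sum $1=\sum_jc_jm_j$.
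\end{proof}

\begin{lemma}\label{lem:kernel}
If $m_j\ne0$, then $\sigma(N_j,r)=\sgn(m_j)\cdot\sigma(\wt X)$.
\end{lemma}

\begin{proof}
Write $A=A_j$, $N=N_j$ and $m=m_j$, and let $B$ be the closure of $Y\setminus A$. Then $Y=A\cup_NB$. Put $C=C_*(N)$ and $E=C_*(\wt X)$, with duality isomorphisms $\varphi\colon C^{n-*}\to C$ and $\psi\colon E^{n-*}\to E$. Put $b=\varphi^{-1}$.

By means of $\iota$ we regard $\calk(\wt X)$ as a full subcategory of $\calk(Y)$. The two control maps $N\to Y$, namely $\iota r$ and the inclusion, are at bounded distance, so they define the same object $C$. All equations below hold in $\calk(Y)$.

\smallskip\noindent\emph{Step 1: Splitting off the kernel.}
Since $r_*[N]=m[\wt X]$, naturality of the cap product gives $r\varphi r^*=m\psi$. Hence
\[
r^!:=\varphi r^*(m\psi)^{-1}\colon E\to C
\]
is a right inverse of $r$. Complete $r$ to an exact triangle $K\xrightarrow{\kappa}C\xrightarrow{r}E\to\Sigma K$ in $\calk(\wt X)$. Then $(r^!,\kappa)\colon E\oplus K\to C$ is an isomorphism.

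From $br^!=r^*(m\psi)^{-1}$ we get
\[
\kappa^*br^!=(r\kappa)^*(m\psi)^{-1}=0,\qquad (r^!)^*br^!=(m\psi)^{-1}.
\]
So $(C,b)$ is the orthogonal sum of $(E,(m\psi)^{-1})$ and $(K,b_K)$, where $b_K:=\kappa^*b\kappa$. In particular $b_K$ is an isomorphism. The first summand represents $\sgn(m)\cdot\sigma(\wt X)$. It remains to show that $(K,b_K)$ represents zero.

\smallskip\noindent\emph{Step 2: If $\alpha\colon K\to E$ satisfies $\iota\alpha=0$ in $C_*(Y)$, then $\alpha=0$.}
The complex $K$ is supported near $\Gamma$, and a nullhomotopy of $\iota\alpha$ is bounded. So this nullhomotopy takes values in $C_*(U')$ for some subcomplex $U'\supseteq U$ near $\Gamma$. Lemma~\ref{lem:extension} gives $\alpha=r_{U'}\iota\alpha=0$.

\smallskip\noindent\emph{Step 3: Decomposing $\kappa$.}
The inclusions give the Mayer-Vietoris triangle
\[
C\xrightarrow{(i_A,-i_B)}C_*(A)\oplus C_*(B)\xrightarrow{j_A+j_B}C_*(Y)\to\Sigma C .
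\]
By Lemma~\ref{lem:extension} we have $j_Ai_A=j_Bi_B=\iota r$. The morphism $(i_A\kappa,0)$ is therefore sent to $\iota r\kappa=0$ by $j_A+j_B$. So it lifts to a morphism $e\colon K\to C$, which means
\begin{equation}\label{eq:e}
i_Be=0\qquad\text{and}\qquad i_A(\kappa-e)=0 .
\end{equation}
Now $\iota re=j_Bi_Be=0$, and Step~2 gives $re=0$. Hence $e=\kappa\varepsilon$ for an endomorphism $\varepsilon$ of $K$.

\smallskip\noindent\emph{Step 4: Both summands are isotropic.}
Lefschetz duality for $(B,N)$ says that
\[
C_*(B)^{n-*}\xrightarrow{\varphi i_B^*}C\xrightarrow{i_B}C_*(B)
\]
is part of an exact triangle. By~\eqref{eq:e} we can write $e=\varphi i_B^*\xi$ for some $\xi$. Therefore
\[
e^*be=e^*i_B^*\xi=(i_Be)^*\xi=0 .
\]
The same argument applies to $(A,N)$ and $\kappa-e$. We conclude
\begin{equation}\label{eq:iso}
\varepsilon^*b_K\varepsilon=0\qquad\text{and}\qquad(1-\varepsilon)^*b_K(1-\varepsilon)=0 .
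\end{equation}

\smallskip\noindent\emph{Step 5: The kernel is isometric to its negative.}
Expanding~\eqref{eq:iso} gives $b_K=\varepsilon^*b_K+b_K\varepsilon$. Composing with $\varepsilon$ gives $b_K\varepsilon=b_K\varepsilon^2$, so $\varepsilon$ is idempotent. Hence $u:=2\varepsilon-1$ satisfies $u^2=1$, and
\[
u^*b_Ku=4\varepsilon^*b_K\varepsilon-2(\varepsilon^*b_K+b_K\varepsilon)+b_K=-b_K .
\]
Since $\calk(\wt X)$ is a full subcategory, $u$ is an isometry between $(K,b_K)$ and $(K,-b_K)$ in $\calk(\wt X)$. So the class of $(K,b_K)$ in the rational vector space $\call_n(\wt X)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:hyper}]
Lemmas~\ref{lem:mu} and~\ref{lem:kernel} give
\[
\sigma(\wt X)=|m_j|\cdot\mu(\wt X)\qquad\text{whenever }m_j\neq0 .
\]
By Lemma~\ref{lem:gcd} there is such an index $j$. If $\mu(\wt X)=0$, the claim follows. Otherwise all non-zero $m_j$ have the same absolute value, and this value is $1$ by Lemma~\ref{lem:gcd}.
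\end{proof}

\section{Computing the structure group and the index}\label{sec:index}

In this section $\Gamma$ is a Farrell-Jones group. As before, $X$ is a finite model for $B\Gamma$ which is an oriented Poincar\'e complex of dimension $n\ge5$.

\subsection{The total surgery obstruction}

Let $\bfL$ be the periodic quadratic $L$-spectrum of $\IZ$, let $\bfL\langle1\rangle$ be its $1$-connective cover, and let $\bfL^\bullet$ be the connective symmetric $L$-spectrum. Let $\widehat\bfL$ be the cofiber of the symmetrization map $\bfL\langle1\rangle\to\bfL^\bullet$. We have $\pi_0\bfL^\bullet=\pi_0\widehat\bfL=\IZ$, and the higher homotopy groups of $\widehat\bfL$ are finite.

The \emph{leading term} of a class in $H_n(X;\bfL^\bullet)$ or $H_n(X;\widehat\bfL)$ is its image in $H_n(X;\IZ)$. A class in $H_n(X;\widehat\bfL)$ with leading term zero is torsion.

\begin{theorem}[Ranicki {\cite[Sections~15--17]{Ranicki}}]\label{the:Ranicki}\
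\begin{enumerate}
\item\label{R:seq} The structure group $\IS_n(X)$ is the $n$-th relative group of the assembly map $H_*(X;\bfL\langle1\rangle)\to L_*(\IZ\Gamma)$. There is a group $VL^n(X)$ with exact sequences
\begin{gather*}
L_n(\IZ\Gamma)\to VL^n(X)\xrightarrow{J}H_n(X;\widehat\bfL),\\
H_n(X;\bfL^\bullet)\xrightarrow{A}VL^n(X)\xrightarrow{\partial}\IS_n(X),
\end{gather*}
where $JA$ is induced by $\bfL^\bullet\to\widehat\bfL$;
\item There is a forgetful map $F\colon VL^n(X)\to L^n(\IZ\Gamma)$. Its composite with the map from $L_n(\IZ\Gamma)$ is symmetrization, and $FA$ is the symmetric assembly map;
\item\label{R:tso} There is a class $v(X)\in VL^n(X)$ such that $Fv(X)=\sigma^*(X)$ and $Jv(X)$ has leading term $[X]$. The total surgery obstruction $s(X):=\partial v(X)$ vanishes if and only if $X$ is homotopy equivalent to a closed $n$-manifold;
\item\label{R:mfd} A map $g\colon M\to X$ from a closed oriented smooth $n$-manifold determines a class $[M,g]\in H_n(X;\bfL^\bullet)$ with leading term $g_*[M]$ and with $FA[M,g]=\sigma^*(M,g)$. This defines a transformation of homology theories from oriented bordism to $H_*(-;\bfL^\bullet)$, given on a point in degrees $4k$ by the signature.
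\end{enumerate}
\end{theorem}

The next lemma is standard, compare~\cite[Section~1]{BLW}.

\begin{lemma}\label{lem:structure}\
\begin{enumerate}
\item\label{str:Z} The group $\IS_n(X)$ is infinite cyclic;
\item\label{str:onto} Every element of $L^n(\IZ\Gamma)\otimes\IQ$ has a positive integral multiple of the form $\sigma^*(M,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{str:Z} The assembly map $H_*(X;\bfL)\to L_*(\IZ\Gamma)$ is bijective by Theorem~\ref{the:FJ}. Hence $\IS_n(X)\cong H_n(X;\bfL/\bfL\langle1\rangle)$. The spectrum $\bfL/\bfL\langle1\rangle$ has no homotopy in positive degrees, and $X$ has no homology above degree $n$. So this group is $H_n(X;L_0(\IZ))\cong\IZ$.

\eqref{str:onto} Rationally, both $H_n(X;\bfL)$ and $H_n(X;\bfL^\bullet)$ are $\bigoplus_{k\ge0}H_{n-4k}(X;\IQ)$. Symmetrization is a rational isomorphism compatible with assembly, so $FA$ is a rational isomorphism. The transformation of Theorem~\ref{the:Ranicki}~\eqref{R:mfd} is rationally surjective on a point, because $\mathbb{CP}^{2k}$ has signature $1$. Hence it is rationally surjective on $X$.
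\end{proof}

\subsection{The transfer to bounded $L$-theory}

\begin{theorem}\label{the:nonzero}
The element $\mu(\wt X)$ is non-zero and spans the image of the transfer.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:structure}~\eqref{str:onto} and~\eqref{eq:trM}, the image of $\tr$ is contained in $\IQ\cdot\mu(\wt X)$. So it suffices to show $\tr\ne0$.

For a ring $R$, let $\calf(R)$ be the category of based finitely generated free $R$-modules. Let $\Gamma$ act trivially on $\calf(\IZ)$, and on
\[
\cala:=\prod_{\gamma\in\Gamma}\calf(\IR)
\]
by right translation of the factors. An object of $\cala[\Gamma]$ is a family $(V_\gamma)_{\gamma\in\Gamma}$. A morphism is a matrix whose entry at $(\gamma,\gamma')$ vanishes unless $\gamma^{-1}\gamma'$ lies in some finite set. Thus $\cala[\Gamma]$ is $\calc(\Gamma)$. The diagonal functor $\Delta\colon\calf(\IZ)\to\cala$ is equivariant, and the induced functor of group categories is the one defining the transfer.

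Suppressing the decoration $\langle-\infty\rangle$, we obtain a commutative diagram
\[
\xymatrix{
H_n(\Gamma;L_0(\IZ))\ar[d]_{\Delta_*}
&H_n^\Gamma(E\Gamma;\bfL_{\calf(\IZ)})\ar[l]\ar[r]^-{\cong}\ar[d]_{\Delta_*}
&L_n(\IZ\Gamma)\ar[d]^{\tr}\\
H_n(\Gamma;L_0(\cala))
&H_n^\Gamma(E\Gamma;\bfL_\cala)\ar[l]\ar[r]^-{\cong}
&L_n(\calc(\Gamma)).}
\]
The arrows pointing to the right are bijective by Theorem~\ref{the:FJ}. Those pointing to the left are edge homomorphisms of the Atiyah-Hirzebruch spectral sequences. They are defined because $H_p(\Gamma;-)$ vanishes for $p>n$. The upper one is rationally surjective, since the spectral sequence for trivial coefficients collapses rationally.

The projections to the factors of $\cala$, followed by the signature, give a map of $\IZ\Gamma$-modules $L_0(\cala)\to\map(\Gamma,\IZ)$. Its composite with $\Delta_*$ identifies $L_0(\IZ)\cong\IZ$ with a non-trivial group of constant functions. Under Poincar\'e duality, the induced map
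\[
H_n(\Gamma;L_0(\IZ))\to H_n(\Gamma;\map(\Gamma,\IZ))
\]
becomes the corresponding map on $\Gamma$-invariants, which is injective. Hence the left vertical arrow is an injection of an infinite cyclic group. It follows that the middle vertical arrow, and therefore $\tr$, is rationally non-zero.
\end{proof}

\begin{definition}[Index]\label{def:index}
The \emph{index} $\ind(\Gamma)$ is the rational number determined by
\[
\sigma(\wt X)=\ind(\Gamma)\cdot\mu(\wt X).
\]
\end{definition}

Reversing the orientation of $X$ changes the sign of both $\sigma(\wt X)$ and $\mu(\wt X)$. Independence of the model $X$ is the case $\Gamma=\Gamma'$ of the following argument.

\begin{proof}[Proof of Theorem~\ref{the:index}~\eqref{index:QI}]
Let $X$ and $X'$ be finite models for $B\Gamma$ and $B\Gamma'$. By Lemma~\ref{lem:extension}, a quasi-isometry yields a bounded homotopy equivalence $h\colon\wt X\to\wt X'$. Orient $X'$ such that $h_*[\wt X]=[\wt X']$.

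The map $h$ induces an isometry of the two Poincar\'e complexes in $\calk(\wt X')$, so $h_*\sigma(\wt X)=\sigma(\wt X')$. Composition with $h$ preserves degrees, so $h_*\mu(\wt X)=\mu(\wt X')$. The claim follows from Theorem~\ref{the:nonzero}.
\end{proof}

\section{Existence of manifold models}\label{sec:existence}

\begin{proof}[Proof of Theorem~\ref{the:index}~\eqref{index:one}]
Suppose that $\Gamma=\pi_1(M)$ for a closed aspherical manifold $M$. Then $\Gamma$ acts properly on $\wt M\times\IR$. Remark~\ref{rem:actions} and Theorem~\ref{the:hyper} give $\ind(\Gamma)=1$.

Conversely, suppose $\ind(\Gamma)=1$. By Lemma~\ref{lem:structure}~\eqref{str:onto} there are an integer $d\ge1$ and a map $g\colon M\to X$ from a closed oriented smooth $n$-manifold with
\begin{equation}\label{eq:d}
d\cdot\sigma^*(X)=\sigma^*(M,g)\quad\text{in } L^n(\IZ\Gamma)\otimes\IQ .
\end{equation}
Applying the transfer and~\eqref{eq:trM} gives $d\cdot\mu(\wt X)=\deg(g)\cdot\mu(\wt X)$. So $\deg(g)=d$ by Theorem~\ref{the:nonzero}. Consider
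\[
z:=d\cdot v(X)-A[M,g]\in VL^n(X).
\]
The leading term of $Jz$ is $d[X]-g_*[M]=0$, so $Jz$ is torsion. By Theorem~\ref{the:Ranicki}~\eqref{R:seq}, the image of $z$ in $VL^n(X)\otimes\IQ$ comes from an element $\theta\in L_n(\IZ\Gamma)\otimes\IQ$. The symmetrization of $\theta$ is $Fz$, which vanishes rationally by~\eqref{eq:d}. Hence $\theta=0$ and $z$ is torsion.

Thus $d\cdot s(X)=\partial z$ is a torsion element of $\IS_n(X)$. By Lemma~\ref{lem:structure}~\eqref{str:Z} we get $s(X)=0$. Now Theorem~\ref{the:Ranicki}~\eqref{R:tso} provides the manifold.
\end{proof}

To treat non-orientable groups we use the following result. It is the case of the Existence Theorem in~\cite[Section~1]{DL} in which there are no non-trivial finite subgroups. It holds because the transfer for a finite covering is injective on the infinite cyclic structure group, see~\cite[Section~8]{DL}.

\begin{theorem}[Davis-L\"uck]\label{the:DL}
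Let $\Gamma$ be a group with a finite model for $B\Gamma$, and let $\pi\subseteq\Gamma$ be a normal subgroup of finite index. Suppose that $\pi$ is a Farrell-Jones group and is the fundamental group of a closed aspherical manifold of dimension $n\ge5$. Then $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Assertion~\eqref{main:mfd} implies~\eqref{main:equiv} by Remark~\ref{rem:actions}. Taking the product with $\IR$ shows that~\eqref{main:equiv} implies~\eqref{main:emb} and that~\eqref{main:mfd} implies~\eqref{main:act}.

Suppose that~\eqref{main:emb} or~\eqref{main:act} holds. In both cases $\Gamma$ has an admissible embedding into an $(n+1)$-manifold, in the second case by Remark~\ref{rem:actions}. Let $\pi\subseteq\Gamma$ be the kernel of the orientation character. It is a finitely presented orientable Farrell-Jones $PD_n$-group, and the restriction of the embedding to $\pi$ is admissible.

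Theorem~\ref{the:hyper} gives $\ind(\pi)=1$. By Theorem~\ref{the:index}~\eqref{index:one}, $\pi$ is the fundamental group of a closed aspherical $n$-manifold. By Theorem~\ref{the:DL}, so is $\Gamma$.
\end{proof}

Corollary~\ref{cor:codim} follows, since every subgroup of $\pi_1(W)$ is a Farrell-Jones group acting properly on $\wt W$.

For Theorem~\ref{the:QI} we still have to establish Poincar\'e duality. The following lemma is a variant of the results of~\cite{Gersten,Li}.

\begin{lemma}\label{lem:PD}
Let $\Gamma$ be a finitely generated Farrell-Jones group of finite cohomological dimension. Suppose that there is a coarse equivalence $f\colon\Gamma\to Y$ to a uniformly contractible manifold of dimension $n\ge5$. Then $\Gamma$ is a finitely presented $PD_n$-group.
\end{lemma}

\begin{proof}
Let $P_a(\Gamma)$ be the Rips complex with parameter $a$. As in Lemma~\ref{lem:extension}, $f$ extends to a map $P_a(\Gamma)\to Y$ which sends simplices to sets of uniformly bounded diameter. For large $R$ the open balls of radius $R$ around the points $f(\gamma)$ cover $Y$. A subordinate partition of unity defines a map $Y\to P_{a'}(\Gamma)$ for some $a'$.

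The composite moves points by a bounded amount. So it is linearly homotopic to the inclusion in $P_{a''}(\Gamma)$ for large $a''$. Since $Y$ is contractible, the inclusion $P_a(\Gamma)\to P_{a''}(\Gamma)$ is nullhomotopic. By Brown's criterion~\cite{Brown}, $\Gamma$ is finitely presented and of type FP$_\infty$.

As its cohomological dimension is finite, $\Gamma$ is of type FP. Hence it has a finite model $X$ for $B\Gamma$ by Theorem~\ref{the:FJ}. By Lemma~\ref{lem:extension}, $\wt X$ is properly homotopy equivalent to $Y$. Therefore
\[
H^k(\Gamma;\IZ\Gamma)\cong H^k_c(\wt X)\cong H_c^k(Y)\cong H_{n-k}(Y),
\]
which is $\IZ$ for $k=n$ and zero otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:QI}]
By Remark~\ref{rem:actions}, the group $\Lambda$, and hence $\Gamma$, is coarsely equivalent to a uniformly contractible $n$-manifold. Apply Lemma~\ref{lem:PD} and Theorem~\ref{the:main}.
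\end{proof}

\section{Comparisons}\label{sec:comparisons}

\subsection{Homology manifolds}

In~\cite{BLW} one first realizes $B\Gamma$ by a homology manifold, using~\cite{BFMW}, and then reads off Quinn's obstruction at the boundary of the group. Ferry, L\"uck and Weinberger~\cite{FLW} follow this route to prove a stable version of the Cannon Conjecture. The number $\ind(\Gamma)$ plays the role of Quinn's index, in the normalization in which manifolds have index $1$.

Our proof uses neither homology manifolds nor a compactification. We also do not need to know beforehand that the Spivak fibration of $B\Gamma$ has a topological reduction.

\subsection{Coarse assembly maps}

The idea of expressing a coarse assembly map as an equivariant assembly map with product coefficients is due to Yu~\cite{Yu} in operator $K$-theory. Zeggel~\cite{Zeggel} studies the relation between the Farrell-Jones Conjecture with coefficients and bounded assembly maps for box spaces. We need only the top-dimensional statement, Theorem~\ref{the:nonzero}. It requires no assumption on the asymptotic dimension.

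Lemma~\ref{lem:gcd} is a form of the coarse Jordan separation theorem of Kapovich and Kleiner~\cite{KK}. Lemma~\ref{lem:kernel} is a bounded version of Novikov's argument for the homotopy invariance of signatures in codimension one, compare~\cite{PRW}.

\subsection{Low dimensions and torsion}

Let $\Gamma$ be a finitely presented Farrell-Jones $PD_n$-group with $n\le4$ which satisfies one of the assertions~\eqref{main:equiv}, \eqref{main:emb} or~\eqref{main:act} of Theorem~\ref{the:main}. Taking products with $\IR^{5-n}$, we see that $\Gamma\times\IZ^{5-n}$ is the fundamental group of a closed aspherical $5$-manifold.

If in Theorem~\ref{the:QI} we assume only that $\Gamma$ has finite virtual cohomological dimension, the conclusion holds for every torsionfree subgroup of finite index. Finite cohomological dimension is necessary for the conclusion of Theorem~\ref{the:QI}. We do not address whether it follows from torsionfreeness, compare~\cite[Question~4.44]{Li}.

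\subsection{Higher codimension}

We do not settle Wall's Question for all Farrell-Jones groups. Every group with a finite classifying space acts properly on a contractible manifold of some dimension. So removing the bound on the dimension in Theorem~\ref{the:main}~\eqref{main:act} would amount to an affirmative answer for $n\ge5$. Our argument does not extend to codimension two, since it needs a separating hypersurface.

Theorem~\ref{the:main} does show that a Farrell-Jones counterexample of dimension $n\ge5$ has action dimension at least $n+2$ in the sense of~\cite{BKK}, and that it coarsely embeds into no uniformly contractible manifold of dimension $n+1$.

\end{document}
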